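# The Green–Griffiths–Lang conjecture for surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complex projective surface of general type contains only finitely many rational and elliptic curves, and that these contain every entire curve. It follows that every Ahlfors current on such a surface is a finite combination of these curves. We also bound the degree of a curve linearly in terms of its geometric genus.

## 1. Results

Huynh and Xie [HX] showed that Ahlfors currents on a ruled surface can have diffuse parts and can charge infinitely many curves. The main reason for studying these currents is the Green–Griffiths–Lang conjecture, which predicts that nothing of the kind happens on a surface of general type. We prove this conjecture for surfaces.

Throughout, $X$ is a smooth complex projective surface of general type.

**Theorem 1.** *The surface $X$ contains only finitely many curves of geometric genus at most $1$. Every nonconstant holomorphic map $\mathbb C\to X$ has its image in one of them.*

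**Theorem 2.** *For every ample class $A$ there is $\varepsilon>0$ such that $2g(C)-2\ge\varepsilon\,A\cdot C$ for all but finitely many irreducible curves $C\subset X$. Here $g$ is the geometric genus.*

**Corollary 3.**

1. *Every Ahlfors current on $X$ is a combination of the finitely many rational and elliptic curves of $X$.*
2. *$X$ is Kobayashi hyperbolic if and only if it contains no rational or elliptic curve.*
3. *A very general surface of degree $d\ge5$ in $\mathbb P^3$ is Kobayashi hyperbolic.*

These follow from Theorem 1 together with, respectively, Duval's theorem (§6), Brody's lemma, and Xu's theorem [Xu] that the surfaces in (3) contain no rational or elliptic curve. Our constants are not effective, and we make no claim in higher dimension.

**Previous results.** Green and Griffiths [GG] showed that entire curves in $X$ satisfy an algebraic differential equation, in general of high order. McQuillan [M] proved algebraic degeneracy when the equation has order one. With Bogomolov's work [Bo], this gives Theorem 1 when $\Omega_X$ is big, for example when $c_1^2>c_2$. Surfaces of maximal Albanese dimension are treated in [Lu], and degree bounds for curves with restricted singularities are in [LM].

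Recent work concerns generic members of particular families. Hyperbolicity of general surfaces in $\mathbb P^3$ has reached degree $15$ [R1, R2], and very general Horikawa surfaces are studied in [R3]. The preprint [R4] announces hyperbolicity of almost every hypersurface in the optimal range of degrees. Theorems 1 and 2 assume nothing about Chern numbers, irregularity or genericity.

**Method.** An equation of arbitrary order defines a foliation by curves on a variety $Z$ dominating $\mathbb P(T_X)$. We do not resolve its singularities. Instead we prove two new statements.

- Proposition 7 uses Brunella's leafwise Poincaré metric to construct an "adapted" Kähler form on which a hypothetical counterexample has arbitrarily small degree.
- Proposition 4 shows that an adapted form has degree bounded below on every sufficiently diffuse current tangent to the contact distribution.

**Conventions.** We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and describe metrics on line bundles by local weights. Constants $c_n,C_n>0$ depend only on $n$. Pullbacks are often omitted.

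By Kodaira's lemma, write $K_X=[A]+D_0$, where $A$ is a Kähler form and $D_0$ is an effective $\mathbb Q$-divisor. This gives a continuous volume form $\Psi$ on $X$, vanishing along $D_0$, whose local weight has curvature $A+[D_0]$. It satisfies $\Psi\le CA^2$. It suffices to prove Theorem 2 for this $A$.

We use the following standard facts [D1]. On a projective manifold there is an ample $H_0$ such that $(lL+H_0)\otimes\mathcal J(l\varphi)$ is globally generated for every psh weight $\varphi$ on a line bundle $L$. Generators $h_i$ define a weight on $L$,
$$\varphi^{[l]}=\tfrac1l\Big(\log\sum|h_i|^2-\psi_{H_0}\Big),$$
where $\psi_{H_0}$ is a smooth positive weight. One has $\varphi\le\varphi^{[2l]}+O(1)\le\varphi^{[l]}+O(1)$. The generic Lelong numbers of $\varphi^{[l]}$ along any divisor on any modification converge to those of $\varphi$.

## 2. An inequality for Legendrian currents

Let $Y=\mathbb P(T_X)$ be the threefold of tangent directions, with local contact form $\theta_0=dy-p\,dx$. Let $\pi:Z\to Y$ be a surjective morphism from a projective manifold of dimension $n$. Put $\theta=\pi^*\theta_0$, and fix a Kähler form $\omega$ on $Z$.

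A closed positive current $T$ of bidimension $(1,1)$ is **Legendrian** if $T\wedge i\theta\wedge\bar\theta=0$. Set
$$\lambda(T)=\sup_S\int\nu(S,x)\,T\wedge\omega ,$$
where $S$ runs over the closed positive $(1,1)$-currents in $[\omega]$ and $\nu$ is the Lelong number. By Siu's theorem, $\lambda(T)=0$ if $T$ charges no proper subvariety.

A Kähler form $P$ on $Z$ is **adapted** if there are a simple normal crossing divisor $D$ and a form $\vartheta$ on $Z\setminus D$ such that:

- locally $\vartheta=e^u\,i\theta\wedge\bar\theta$ with $u$ smooth;
- $dd^cu$ extends smoothly to $Z$, and $dd^cu\ge A-P$;
- $\vartheta$ is bounded by a metric of Poincaré type along $D$.

**Proposition 4.** *There is $\varepsilon_n>0$, depending only on $n$, with the following property. If $P$ is adapted, there are a divisor $B\subset Z$ and $\lambda_0>0$ such that $P\cdot T>\varepsilon_n$ for every Legendrian $T$ with $A\cdot T=1$, $\lambda(T)\le\lambda_0$ and no mass on $B$.*

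### 2.1. Smoothing the current

Call a form *tame* along $B=\{s=0\}$ if it is smooth off $B$ and it and its first derivatives are $O(|s|^{-N})$ for some $N$.

**Lemma 5.** *There is a divisor $B$ with the following property. Let $L$ be a Kähler class, let $T$ be Legendrian with no mass on $B$, and let $\delta>0$. There are tame integrable real $(n-1,n-1)$-forms $\tau$ and $e\ge0$ such that:*

1. *$\int\tau\wedge\alpha=T\cdot\alpha$ for every smooth closed $(1,1)$-form $\alpha$ on $Z$;*
2. *$\tau\ge-e$ and $\tau\wedge i\theta\wedge\bar\theta\le e\wedge i\theta\wedge\bar\theta$;*
3. *$\int e\wedge\Theta\le C\lambda(T)+\delta$ for every Kähler form $\Theta\in L$, with $C$ independent of $T$ and $\delta$.*

*Proof.* **Vector fields.** By generic smoothness and the Nullstellensatz, there is an effective divisor on $Y$ whose local equation $s$ satisfies $s\,\pi^*T_Y\subset d\pi(T_Z)$. Let $B$ be its pullback. Then $|\theta|\ge c|s|$.

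The contact vector field with Hamiltonian $h$ is $\eta_h=h\partial_y+h^\sharp$, where
$$h^\sharp=-h_p(\partial_x+p\partial_y)+(h_x+ph_y)\partial_p .$$
Since $\eta_{fh}=f\eta_h+hf^\sharp$, the fields $\eta_h$ with $h\in(s^8)$ generate the coherent sheaf $\mathcal G=\mathcal O\eta_{s^8}+s^8\ker\theta_0$. It satisfies $s^9T_Y\subset\mathcal G\subset s^7T_Y$. Put
$$\mathcal E=\{\xi\in s^6T_Z:\ d\pi(\xi)\in\mathcal O_Z\cdot\mathcal G\}.$$
Then $s^9T_Z\subset\mathcal E\subset s^6T_Z$. Locally $\mathcal E$ is generated by lifts of contact fields and by vertical fields. Each such generator $\eta$ satisfies $\mathcal L_\eta\theta\in\mathcal O\cdot\theta$.

Choose finitely many of these local generators $\eta_j$, and cutoff functions $\chi_j$, so that the fields $\xi_j=\chi_j\eta_j$ generate $\mathcal E$ over smooth functions. Write $[v]$ for the positive $(1,1)$-vector attached to a vector $v$, and put $R=\sum[\xi_j]$. Then $[\eta_j]\le CR$ on the support of $\chi_j$. Also $[v]\le CR$ whenever $|v|\le|s|^9$.

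**Flows.** For complex $t=(t_j)$ with $|t|\le\rho\ll1$, let $\Phi_t$ be the time-one flow of $\sum t_j\xi_j$. In algebraic local coordinates,
$$\Phi_t(x)=x+\sum t_j\xi_j(x)+O(\rho^2|s|^{11}).\tag{1}$$
The remainder has $x$-derivative $O(\rho^2|s|^{10})$ and $t$-derivative $O(\rho|s|^{11})$. In particular, $|s|$ and $R$ change by bounded factors from $x$ to $\Phi_t(x)$.

Let $v\in\ker\theta_x$ be a unit vector, and let $\eta=\sum t_j\chi_j(x)\eta_j$ with the coefficients frozen at $x$. Then
$$a:=\partial\Phi_t(v)=v+D\eta\cdot v+\sum t_j\,\partial\chi_j(v)\,\eta_j+O(\rho^2|s|^{10}),$$
$$b:=\bar\partial\Phi_t(\bar v)=\sum t_j\,\bar\partial\chi_j(\bar v)\,\eta_j+O(\rho^2|s|^{10}).$$
Since $\theta(v)=(\mathcal L_\eta\theta)(v)=0$, Taylor's formula gives $\theta_{\Phi_t(x)}(v+D\eta\cdot v)=O(\rho^2|s|^{11})$. Hence $a=a_0+a_1$, where
$$\theta(a_0)=0,\qquad [a_1]+[b]\le C_1\rho^2R.\tag{2}$$

**The forms.** Write $T=\int[v]\,dm(x,v)$, where $m$ is a measure on unit vectors in $\ker\theta$. Give $t/\rho$ a fixed smooth probability density supported in the unit ball. Define $\tau$ and $e$ by placing $[a]-[b]$ and $C_1\rho^2R$, respectively, at $\Phi_t(x)$ and integrating in $t$ and $m$.

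Thus $\tau$ is the part of bidimension $(1,1)$ of the average of $(\Phi_t)_*T$, which gives assertion 1. Assertion 2 follows from (2). Off $B$, the map $t\mapsto\Phi_t(x)$ is a submersion with singular values at least $c|s|^9$. So both forms are tame.

For $x\notin B$, let $\omega_{x,\rho}$ be the constant Kähler form dual to $\rho^2R(x)$. For this metric, (1) shows that $t/\rho\mapsto\Phi_t(x)-x$ is $C^1$-close to an orthogonal projection. The law of $\Phi_t(x)$ therefore has bounded density and is supported in the $\omega_{x,\rho}$-ball $B_{x,\rho}$ of radius $2$. Hence
$$\int e\wedge\Theta\le C\int I_\rho(\Theta,x)\,dm,\qquad I_\rho(\Theta,x)=\int_{B_{x,\rho}}\Theta\wedge\omega_{x,\rho}^{n-1}.$$

Up to a constant, $I_\rho$ is a sum of averages of $\Theta$-areas of pieces of complex lines. In algebraic coordinates, lines are algebraic curves of bounded degree. So $I_\rho$ is uniformly bounded.

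If $\rho\to0$ and $\Theta_\rho\to S$ weakly, monotonicity of Lelong ratios gives $\limsup I_\rho(\Theta_\rho,x)\le C_n\nu(S,x)$. The constant does not depend on $x$, because Lelong numbers do not depend on coordinates. Weak compactness and Fatou's lemma now give assertion 3 for small $\rho$. ∎

### 2.2. A metric dominating the smoothed current

**Lemma 6.** *Let $\Theta_0$ be a Kähler form of class $L$ and volume $V=L^n$, and let $D$ be a simple normal crossing divisor. Let $\sigma\ge c\,\omega^{n-1}$, with $c>0$, be tame along $B$. Suppose that $\int\sigma\wedge\Theta'\le b$ for every Kähler form $\Theta'\in L$.*

*Then there are a divisor $E\supset B\cup D$ and a complete Kähler form $\Theta=2\Theta_0+dd^c\phi$ on $U=Z\setminus E$, with $\phi\to-\infty$ along $E$, such that*
$$\Theta\ge\tfrac12\Theta_0,\qquad \Theta^{n-1}\ge\frac{V}{2nb}\,\sigma .$$
*Moreover, $\Theta$ dominates a metric of Poincaré type along $D$.*

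The first step uses Yau's theorem as in Popovici [P]. The gluing follows Błocki–Kołodziej [BK].

*Proof.* View $(n-1,n-1)$-forms as Hermitian forms on $\Lambda^{n-1}T_Z$. For $\alpha\ge0$, let $q(\alpha)$ be the largest number with $\alpha^{n-1}\ge q^{n-1}\sigma$. By Minkowski's determinant inequality, $\alpha^{n-1}(W)^{1/(n-1)}$ is concave in $\alpha$ for each $W$. So $q$ is concave and increasing. Diagonalizing $\alpha$ gives $q(\alpha)^{n-1}\ge\alpha^n/(n\,\sigma\wedge\alpha)$. Put $q_0=(V/nb)^{1/(n-1)}$.

**Step 1: a weak solution.** Let $\mu$ be a bounded probability density on a compact set $K\subset Z\setminus B$. Choose smooth positive probability densities $\mu_j\to\mu$ in $L^1$. By Yau's theorem there are Kähler forms $\Theta_j\in L$ with $\Theta_j^n=V\mu_j$. Jensen's inequality for $x^{-1/(n-1)}$ and the measure $\min(\mu,\mu_j)$ gives
$$\liminf\int q(\Theta_j)\,d\mu\ge q_0 .$$

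By Hahn–Banach, $q_0$ lies in the $L^1(K)$-closure of the convex set of functions bounded above by some $q(\Theta')$. Exhausting $Z\setminus B$, we obtain Kähler forms $\Theta'_j\in L$ with $(q_0-q(\Theta'_j))_+\to0$ in $L^1_{\rm loc}(Z\setminus B)$. Let $S=\Theta_0+dd^c\varphi$ be a weak limit. Concavity, applied to averages over small balls, shows that its absolutely continuous part satisfies $q(S_{ac})\ge q_0$ almost everywhere.

**Step 2: local regularization.** Fix a finite atlas with $\Theta_0=dd^c\psi_i$, and put $\varphi_i=\varphi+\psi_i$. Fix a sufficiently ample $H$ and local trivializations. For each large $l$, Nadel's theorem gives a nonzero $h\in H^0(lH)$ with $|h|^2e^{-l\varphi}$ integrable. Put $E=B\cup D\cup\{h=0\}$. In chart $i$, off $E$, define
$$t_i=-\log\big(r|s|^N|h|^{1/l}\big),\qquad \varphi_i^\lambda(x)=\int\varphi_i\big(x+e^{-\lambda t_i(x)}\zeta\big)\chi(\zeta)\,d\zeta\quad(1\le\lambda\le l).$$
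Here $\chi$ is a smooth radial probability density supported in $\frac12\le|\zeta|\le1$. Fix $N$ large, independently of $l$, and then take $r$ small. By tameness, $\sigma\ge\frac12\sigma(x)$ on the ball of integration.

Locally $e^{-\lambda t_i}=|w|$ with $w$ holomorphic. Hence $\varphi_i^\lambda$ is smooth, and
$$dd^c\varphi_i^\lambda\ge\int(I+\zeta\otimes dw)^*S_{ac}(x+w\zeta)\,\chi(\zeta)\,d\zeta .$$
For $W\in\Lambda^{n-1}T_x$, the vector $W_\zeta=\Lambda^{n-1}(I+\zeta\otimes dw)W$ is holomorphic in $\zeta$. So $\sigma(x)(W_\zeta)^{1/(n-1)}$ is psh in $\zeta$. Minkowski's inequality and the submean inequality give
$$(dd^c\varphi_i^\lambda)^{n-1}\ge\tfrac12q_0^{n-1}\sigma.\tag{3}$$
By concavity, (3) also holds for $\tilde\varphi_i=\frac1{\log l}\int_1^l\varphi_i^\lambda\,\frac{d\lambda}\lambda$.

**Step 3: gluing.** Let $M(t)$ be the supremum of $\varphi_i$ on the ball of centre $x$ and radius $e^{-t}$. It is convex, decreasing and bounded above. The mean value inequality for $h$ gives
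$$M(t)\ge-2t_i(x)-2nt/l-C_l .$$
On overlaps, $|t_i-t_k|\le C$ with $C$ independent of $l$ and $r$. By Harnack's inequality, the spherical mean at radius $e^{-t}$ differs from $M(t)$ by at most $C_n(M(t)-M(t+\log2))$. Consequently, uniformly as $r\to0$,
$$|(\varphi_i^\lambda-\psi_i)-(\varphi_k^\lambda-\psi_k)|\le C\lambda\,|M'(\lambda t_i/2)|+o(1).$$
Integrating in $\lambda$ gives
$$|(\tilde\varphi_i-\psi_i)-(\tilde\varphi_k-\psi_k)|\le C\,\frac{M(t_i/2)-M(lt_i/2)}{t_i\log l}+o(1)\le\frac{C'}{\log l}+o(1).$$

Choose smooth functions $\rho_i\le0$, equal to $0$ on a smaller cover and to $-1$ near the boundary of chart $i$. Fix a small $\kappa>0$. Choose $l$, and then $r$, so that the differences above are less than $\kappa/3$. A regularized maximum $\phi_0$ of the functions $\tilde\varphi_i-\psi_i+\kappa\rho_i$ is then smooth and bounded above on $U$. At each point, $\Theta_0+dd^c\phi_0+C\kappa\omega$ dominates a convex combination of the $dd^c\tilde\varphi_i$.

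Finally, add to $\phi_0$ small multiples of $-\log(-\log\|s_G\|^2)$, for $G=E$ and for each component $G$ of $D$. The resulting $\phi$ has all the required properties. ∎

On each compact subset of $U$, the form $\Theta$ agrees with a Kähler form on $Z$ of class $2L$, obtained from a regularized maximum of $\phi$ and a very negative constant. So integrals over $U$ of products of $\Theta$ and closed semipositive forms are bounded by the corresponding intersection numbers. In particular, $U$ has finite volume. For the same reason, $\int_U\sigma\wedge\Theta\le2b$.

### 2.3. Proof of Proposition 4

We will choose $\varepsilon=\varepsilon_n$ and $K=K_n\ge2$. Suppose that $P\cdot T\le\varepsilon$. Put
$$\Theta_0=P+\varepsilon A,\qquad L=[\Theta_0],\qquad a=A\cdot L^{n-1}>0 .$$
Then $L^n\ge\varepsilon a$ and $L\cdot T\le2\varepsilon$.

Apply Lemma 5 and set $\sigma=\tau+Ke+\kappa\omega^{n-1}$. Thus $-\sigma\le\tau\le\sigma$ and $\sigma\ge(K-1)e$. If $\lambda_0$, $\delta$ and $\kappa$ are small, Lemma 6 applies with $b=3\varepsilon$. It gives $(U,\Theta)$ with
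$$\Theta^{n-1}\ge c_n\,a\,\sigma.\tag{4}$$
From now on, norms, traces, volumes and $\Delta=\operatorname{tr}dd^c$ refer to $\Theta$. The forms $\vartheta$, $dd^cu$, $A$ and $\Theta_0$ are bounded.

**Step 1: a form of positive square.** Put $\Xi=\Theta^{n-2}$. For real $(1,1)$-forms in $L^2$, put $Q(\alpha,\alpha')=\int_U\alpha\wedge\alpha'\wedge\Xi$. Define $\beta$ pointwise by $\beta\wedge\Xi=\tau$. Then $|\beta|\le C_n/a$ by (4), and $|\beta|\,\Theta^n\le C_n\,\sigma\wedge\Theta$. Hence
$$|Q(\beta,\beta)|\le C_n\varepsilon/a .$$
For $M=2\Theta_0+\Theta$ we have
$$Q(A,M)\le2^na,\qquad Q(\beta,A)=1,\qquad Q(\beta,M)\le10\varepsilon .$$
Set $t=2^{n+1}a$ and $w=A-M+t\beta$. Then $Q(w,A)>0$, and
$$Q(w,w)\ge-2^{n+1}a+2t(1-10\varepsilon)-C_n\varepsilon a>0$$
if $\varepsilon_n$ is small enough. If $K_n$ is large enough, Lemma 5(2) and (4) give
$$t\,\beta\wedge\vartheta\wedge\Xi\le t\,e\wedge\vartheta\le\tfrac12\,\Theta^{n-1}\wedge\vartheta.\tag{5}$$

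**Step 2: the Hodge index argument.** This step adapts an idea of Buchdahl and Lamari [Bu, La]. Call an $L^2$ form *weakly closed* if it is $Q$-orthogonal to $dd^cC_c^\infty(U)$. The forms $A,\Theta_0,\Theta$ are weakly closed, and so is $\beta$ by Lemma 5(1). Pointwise,
$$n(n-1)\,\alpha^2\wedge\Xi=\big((\operatorname{tr}\alpha)^2-|\alpha|^2\big)\Theta^n .$$

Let $\alpha$ be weakly closed with $Q(\alpha,\Theta)=0$. By completeness, harmonic $L^2$ functions are constant. So there are $h_j\in C_c^\infty$ with $\Delta h_j\to\operatorname{tr}\alpha$ in $L^2$. Then
$$Q(\alpha,\alpha)=Q(\alpha-dd^ch_j,\alpha-dd^ch_j)\le\|\operatorname{tr}\alpha-\Delta h_j\|_2^2\to0 .$$
By Cauchy–Schwarz, any two weakly closed forms satisfying $Q(\alpha,\alpha)\ge0$ and $Q(\alpha,\Theta)\ge0$ therefore pair nonnegatively. The form $A$ satisfies these conditions. So does $w$, because $Q(w,w)>0$ and $Q(w,A)>0$.

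Let $\mathcal C$ be the cone of $L^2$ forms with $\operatorname{tr}\alpha\ge|\alpha|$ almost everywhere. It contains the semipositive forms, and it is self-dual for $Q$, both pointwise and after integration. We have shown that $Q(w,\gamma)\ge0$ for every weakly closed $\gamma\in\mathcal C$. By Hahn–Banach, there are $g_k\in C_c^\infty(U)$ with
$$w+dd^cg_k=\gamma_k+r_k,\qquad\gamma_k\in\mathcal C,\qquad\|r_k\|_2\to0.\tag{6}$$
In particular $\Delta g_k\ge-C_0-C_n|r_k|$, where $C_0=\sup|\operatorname{tr}w|$.

**Step 3: an upper bound in measure.** Put $\Lambda=2+C_0/n$. Choose a compact $K_0\subset U$ with $\Lambda^n\int_{U\setminus K_0}\Theta^n<L^n$. Choose compact sets $K_k\supset K_0\cup\operatorname{supp}g_k$ exhausting $U$.

By Yau's theorem, there are Kähler forms $\Theta_0+dd^c\psi_k$ on $Z$ whose volume forms are at least $\Lambda^n\Theta^n$ on $K_k\setminus K_0$. On that set, the inequality of arithmetic and geometric means gives $\Delta\psi_k\ge n\Lambda-2n=C_0$. Everywhere, $\Delta\psi_k\ge-2n$. So $v_k=g_k+\psi_k$ satisfies
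$$\Delta v_k\ge-C\mathbf 1_{K_0}-f_k,\qquad\|f_k\|_1\to0 .$$

Fix a connected, smoothly bounded domain $\Omega$ with $K_0\subset\Omega\Subset U$. Add constants so that $v_k$ has median $0$ on $\Omega$. Each $v_k$ has bounded gradient and Laplacian, so we may integrate by parts against $\min((v_k-b)_+,R)$. This gives
$$\int_{\{b<v_k<b+R\}}|\nabla v_k|^2\le CR\operatorname{vol}(\Omega\cap\{v_k>b\})+o(1).\tag{7}$$
Put $m(b)=\limsup_k\operatorname{vol}(\Omega\cap\{v_k>b\})$. For $b\ge0$, the Sobolev–Poincaré inequality on $\Omega$ yields
$$m(b+R)\le\big(C\,m(b)/R\big)^{n/(n-1)} .$$
De Giorgi–Stampacchia iteration gives $m(b_0)=0$ for some $b_0\ge0$. Now use (7) again, then Poincaré's inequality on larger domains and the finiteness of the volume. We obtain
$$\int_{\{b_0<v_k<b_0+2\}}|\nabla v_k|^2\to0,\qquad\operatorname{vol}\{v_k>b_0+1\}\to0.\tag{8}$$

**Step 4: the contradiction.** We use the identity behind the Bogomolov–Sommese theorem, as in [D2]. Let $G$ be smooth, with $G$ and $dd^cG$ bounded, and put $\eta=\partial\theta+\partial(u+G)\wedge\theta$. Then
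$$\partial(e^G\vartheta)=ie^{u+G}\eta\wedge\bar\theta,\qquad i\partial\bar\partial(e^G\vartheta)=i\partial\bar\partial(u+G)\wedge e^G\vartheta+e^{u+G}\eta\wedge\bar\eta .$$
Multiply the second identity by $\chi^2\Xi$, where $\chi$ is a cutoff function, and integrate by parts. By Cauchy–Schwarz, the nonnegative term in $\eta\wedge\bar\eta$ absorbs the cross term, up to $C\int|d\chi|^2e^G|\vartheta|$. Since $U$ is complete and has finite volume, this error tends to zero along suitable cutoffs. Therefore
$$\int_Ue^G(dd^cu+dd^cG)\wedge\vartheta\wedge\Xi\le0.\tag{9}$$

On the other hand, $dd^cu+dd^cv_k\ge A-2\Theta_0+dd^cg_k$. By (5) and (6),
$$(dd^cu+dd^cv_k)\wedge\vartheta\wedge\Xi\ge(\tfrac12\Theta+r_k)\wedge\vartheta\wedge\Xi .$$
Take $G=F(v_k)$, where $F$ is smooth, $0\le F'\le1$, $F(x)=x$ for $x\le b_0+1$, and $F$ is constant for $x\ge b_0+2$. Then
$$dd^cu+dd^cG=F'\,(dd^cu+dd^cv_k)+(1-F')\,dd^cu+F''\,dv_k\wedge d^cv_k .$$
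By (8), the last two terms contribute $o(1)$ to (9). Hence
$$\int_{\Omega\cap\{0\le v_k\le b_0+1\}}\vartheta\wedge\Theta^{n-1}\to0 .$$
These sets have volume at least $\frac12\operatorname{vol}\Omega-o(1)$, and $\vartheta\ne0$ almost everywhere. This is a contradiction. ∎

## 3. From a counterexample to a foliation

We treat two situations together.

- **(C)** There are distinct curves $C_j\subset X$ with $\limsup\,(2g(C_j)-2)/(A\cdot C_j)\le0$.
- **(E)** There is a Zariski dense entire curve $f:\mathbb C\to X$.

Limits in $j$ are taken along a fixed free ultrafilter.

**The field.** Choose a transcendence basis $x,y$ of $\mathbb C(X)$ with $x$ nonconstant on the curves. Let $y_i=d^iy/dx^i$ along them, and put
$$\mathbb K=\mathbb C(X)(y_1,y_2,\dots).$$
In case (E) this is a field of meromorphic functions on $\mathbb C$. In case (C) it is a subfield of the ultraproduct of the fields $\mathbb C(C_j)$. It does not depend on the choice of $x,y$.

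By [GG] (see also [D3]), $X$ carries a nonzero jet differential with values in the dual of an ample bundle, and every such differential vanishes on every entire curve. It also vanishes on all jets in $C_j$ for large $j$. Indeed, its pullback to the normalization is a section of a filtered bundle whose graded line bundles have negative degree.

Write this differential as a polynomial in $x',x'',\dots$ with coefficients in $\mathbb C(X)[y_1,y_2,\dots]$. Polynomial reparametrizations change $x',x'',\dots$ arbitrarily, so all the coefficients vanish in $\mathbb K$. Thus some $y_k$ is algebraic over $\mathbb C(X)(y_1,\dots,y_{k-1})$. Differentiating its minimal equation shows that $\mathbb K=\mathbb C(X)(y_1,\dots,y_k)$.

Let $n$ be the transcendence degree of $\mathbb K$. A **model** is a smooth projective variety $Z$ over $X$ with function field $\mathbb K$. The derivation $d/dx$ defines a foliation by curves $\mathcal F$ on $Z$, whose singular set has codimension at least two. Our curves lift to $Z$ and are tangent to $\mathcal F$. No proper subvariety contains the lift of $f$, or the lifts of almost all the $C_j$.

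**The case $n=2$ does not occur.** In that case $Z$ is a surface of general type. McQuillan's theorem [M] says that an entire curve tangent to a foliation on such a surface is not Zariski dense, which excludes (E). By Jouanolou's theorem [J], a foliated surface with infinitely many invariant curves has a rational first integral. In case (C), almost all the lifts would then be general fibres of a pencil, of fixed degree and fixed genus at least two. This is also impossible.

So $n\ge3$, the element $y_1$ is transcendental over $\mathbb C(X)$, and sufficiently high models map onto $Y$.

**Currents.** In case (C), let $T_Z$ be the limit of the lifts of $[C_j]/(A\cdot C_j)$. Their masses are bounded, because Riemann–Hurwitz gives $\deg(y_i|_{C_j})=O(A\cdot C_j)$ for each $i$.

In case (E), let $\mathsf T(r)=\int_1^r\frac{dt}t\int_{|z|<t}f^*A$. Then $\log r=o(\mathsf T(r))$. Borel's growth argument gives $r_j\to\infty$ with
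$$\mathsf T(r_je^{\delta_j})\le2\mathsf T(r_j),\qquad\delta_j=(\log r_j/\mathsf T(r_j))^{1/2}.$$
Let $g\neq0$ belong to the field generated by $\mathbb K$ and its $z$-derivatives. By the lemma on the logarithmic derivative, $g$ has characteristic $O(\mathsf T(r_j))$ at radius $r_je^{\delta_j/2}$, and
$$m(r_j,g^{(k)}/g)=o(\mathsf T(r_j)).\tag{10}$$
On each model, the lifted disc of radius $r_j$ thus has area $O(\mathsf T(r_j)/\delta_j)$. By Cauchy–Schwarz, the logarithmic integral of the boundary lengths is $O(\delta_j^{1/2}\mathsf T(r_j))$. So the normalized Nevanlinna averages converge to a closed current $T_Z$.

In both cases put $\deg\alpha=T_Z\cdot\alpha$. This degree is compatible with pullback, and $\deg A=1$. It is nonnegative on effective divisors (in case (E), by the First Main Theorem), and hence on pseudoeffective classes.

Let $\operatorname{ram}(Z)\ge0$ be the number of zeros of the derivative of the lift, normalized in the same way and taken in the limit. In case (E) we use the counting function. This number is finite, and it does not increase on passing to a higher model.

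## 4. Adapted forms of small degree

**Proposition 7.** *For every $\varepsilon>0$, any model is dominated by a model carrying an adapted Kähler form $P$ with $\deg P<4\varepsilon$.*

Choose a model $Z\subset\mathbb P^M$, dominating $Y$ and the given model, such that
$$\operatorname{ram}(Z)\le\operatorname{ram}(Z')+\varepsilon\quad\text{for all models }Z'.\tag{11}$$
Let $v$ denote a local generator of $T_{\mathcal F}$. We identify a weight $\varphi$ on $K_{\mathcal F}$ with $\log\|v\|^2$.

Call a weight $u$ on a line bundle $L$ *algebraic* if, on some model, it has the singularities of $\log|s_G|^2$ up to a bounded term, for a $\mathbb Q$-divisor $G$. The divisor need not be effective. Put $\deg u=\deg(L-G)$. Sums, differences, maxima and minima of algebraic weights are algebraic. If $u\le u'+O(1)$, then $\deg u\le\deg u'$.

### 4.1. Taylor coefficients

In §§4.1–4.3, $x=X_a/X_b$ runs over the affine coordinates of $\mathbb P^M$ that are not constant on the leaves, and $y$ runs over the coordinates $X_c/X_b$ with the same denominator. Derivatives are taken along $\mathcal F$. Define algebraic weights on $K_{\mathcal F}$ by
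$$\gamma_{x,m}=\log|v(x)|^2+\max_{y,\ 1\le i\le m}\frac1i\log\Big|\frac1{i!}\frac{d^iy}{dx^i}\Big|^2,\qquad\gamma_m=\min_x\gamma_{x,m}.$$

**Lemma 8.** *For all $m$, $\deg\gamma_m\le\varepsilon$.*

*Proof.* Let $\Gamma$ be the logarithm of the squared $\gamma_m$-norm of the derivative of the lifted curve. Near a point $z_0$ of the source, $\Gamma=k(z_0)\log|z-z_0|^2+O(1)$.

Choose an affine chart containing the image of $z_0$. In it, choose $x$ with the least local multiplicity $\mu$ at $z_0$. The lift has ramification $\mu-1$ there, and $d^iy/dx^i$ has order at least $\mu-i\mu$. Hence $k(z_0)\ge-1$, and $k(z_0)\ge0$ unless some $d^iy/dx^i$ with $i\le m$ has a pole.

If there is a pole, take the least such $i$. Then $d^{i-1}y/dx^{i-1}$ is finite at $z_0$ and has ramification less than $\mu-1$. Let $Z'\to Z$ be a model on which these finitely many functions are morphisms to $\mathbb P^1$. The ramification at $z_0$ drops on $Z'$. By (11), the normalized number of points with $k(z_0)<0$ is at most $\varepsilon$.

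In case (C), the degree of $\gamma_m$ on $C_j$ is $2g(C_j)-2-\sum k(z_0)$, and the lemma follows.

In case (E), Jensen's formula gives the analogous expression, with $2g-2$ replaced by half the mean of $\Gamma$ on $|z|=r_j$. At each point of this circle choose a chart in which all $|y|\le1$. The function $(x')^i\,d^iy/dx^i$ is $y$ times a polynomial in the $y^{(k)}/y$ and $x^{(k)}/x'$. By (10), the mean of $\Gamma$ is at most $o(\mathsf T(r_j))$. ∎

The pole orders of $d^iy/dx^i$ grow at most linearly in $i$. So there is a nonzero section $h$ of some line bundle such that all the weights $\gamma_{x,m}+\log|h|^2$ are psh. They increase with $m$. By Cauchy's existence theorem they are uniformly bounded above on some open set, and hence everywhere. Let $\gamma_x+\log|h|^2$ be their regularized limit.

### 4.2. The Poincaré metric

Put $Z^0=Z\setminus\operatorname{Sing}\mathcal F$. We use the following results of Brunella [Br, §§4–6]. They hold for foliations by curves with arbitrary singularities on compact Kähler manifolds. We may exclude the case of rational leaves, because $X$ is not uniruled.

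- The universal covers of the leaves through a local transversal form a complex manifold, the *covering tube*. It maps meromorphically to $Z$, and locally biholomorphically along the base section. Brunella's leaves contain the ordinary leaves in $Z^0$.
- The leafwise Poincaré metric is a psh weight on $K_{\mathcal F}$, unless it is identically $-\infty$.
- (Theorem 5.1 there.) Restrict the tube to a closed disc $S$ in the transversal. Any compact set over $\partial S$ is enclosed by a real analytic Levi-flat hypersurface $M$, filled by holomorphic sections over $S$. This hypersurface bounds a domain $\Omega$ whose fibres are discs containing the base section.

By Yamaguchi's theorem [Br, Proposition 2.1], the fibrewise Poincaré metric of $\Omega$ is also psh.

Let $\Psi_v$ be the semipositive $(1,1)$-form obtained by contracting the pullback of $\Psi$ with $v$ and $\bar v$. It is a multiple of $i\theta\wedge\bar\theta$.

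**Lemma 9.** *There is a psh weight $\varphi$ on $K_{\mathcal F}$ such that:*

(a) *$\varphi\le\gamma_x$ for every $x$;*

(b) *if $S:\overline{\mathbb D}\to Z^0$ is a disc embedded in a local transversal, and $v$ generates $T_{\mathcal F}$ near it, then $\Psi_v(S'(0))\le C\sup_Se^\varphi$, with $C$ depending only on $\Psi$.*

*Proof.* **Step 1: the Poincaré metric satisfies (b).** Take $M$ and $\Omega$ as above, and let $s$ be the coordinate on $S$. Identify $\Omega_0$ with $\mathbb D$, with the base point at $0$. Extend the boundary coordinate $w$ to $M$ by making it constant on the sections. It is a real analytic CR function, so it extends holomorphically near $M$.

Use $w$ to glue $\mathbb D\times\{1\le|w|\le\infty\}$ to $\Omega$. The result is a holomorphic $\mathbb P^1$-bundle over $\mathbb D$. It has a fibre coordinate $z$ with $z=g_s(w)=w+O(1/w)$ on the added part. Each $g_s$ is univalent, so $|g_s|\le2$ on $|w|=1$. Also $g_0(w)=w$. Schwarz's lemma gives $|g_s(w)-w|\le3|s|$. Thus $\Omega$ contains the bidisc $\{|s|<1/6,\ |z|<1/2\}$.

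This bidisc maps meromorphically to $X$. The pullback of $\Psi$ has density $e^u$, where $u$ is psh and $(dd^cu)^2\ge ce^u$ wherever $u$ is smooth. The Ahlfors–Schwarz lemma for volume forms gives $e^{u(0)}\le C$. The isolated indeterminacy points cause no difficulty: add small logarithmic poles to $u$ there before applying the maximum principle.

We conclude that $\Psi_v(S'(0))\le C\|v\|^2_{\Omega_0}$. By Yamaguchi's theorem, $\|v\|_{\Omega_0}\le\max_{|s|=1}\|v\|_{\Omega_s}$. Exhausting the tube over $\partial S$ gives (b).

**Step 2: Taylor discs become leaves after blowing up.** Let $Z^1\subset Z^0$ be a Zariski open set on which $d/dx$ and the coordinates $y$ are regular and $h\,v(x)\neq0$. The Taylor series of the $y$ define a holomorphic map of generic rank $n$,
$$\Gamma:\{(q,\zeta):q\in Z^1,\ |\zeta|^2<|v(x)|^2e^{-\gamma_x(q)}\}\to Z .$$
Each $\Gamma(q,\cdot)$ is tangent to $\mathcal F$, with derivative $v/v(x)$ at $0$.

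Let $H$ be a hypersurface component of $\Gamma^{-1}(\operatorname{Sing}\mathcal F)$. If the Zariski closure of $\Gamma(H)$ has codimension at least two, blow it up and resolve. This strictly lowers the order along $H$ of the ideal of $n\times n$ minors of $d\Gamma$. After finitely many steps, the closure of the image is a divisor. A general point of $H$ then maps to a regular point of the foliation, and this remains true on higher models.

There are countably many such $H$, for all $x$ together. We obtain a tower of models $Z_k$, all isomorphic over $Z^0$, which treats each $H$ eventually. The remaining bad sets and the indeterminacy loci form a countable union of analytic sets of dimension at most $n-1$. Their projection to $Z^1$ has measure zero.

So, for almost every $q$, each compact subdisc of $\Gamma(q,\cdot)$ lies in a leaf on $Z_k$ for large $k$. By Schwarz's lemma, the Poincaré weights $\varphi_k$ of $Z_k$ satisfy $\limsup\varphi_k\le\gamma_x$ almost everywhere.

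**Step 3: the limit.** Restrict $\varphi_k$ to $Z^0$ and extend it across the singular set to a psh weight on $K_{\mathcal F}$. These weights are uniformly bounded above. Step 1, applied on $Z_k$, shows that they satisfy (b) uniformly, so they do not tend to $-\infty$. Any $L^1$ limit $\varphi$ satisfies (a). It satisfies (b) by Hartogs' lemma. ∎

### 4.3. The degree of the Poincaré metric

The next lemma is a form of the principle that negligible sets are pluripolar; compare [BJ].

**Lemma 10.** *Let $u_m$ be algebraic psh weights on $L$, increasing almost everywhere to a psh weight $u$. Then $\deg u^{[l]}-\deg u_m\to0$ as $l,m\to\infty$, with $l$ a power of $2$.*

*Proof.* Let $B_m$ and $Q_l$ be the classes $L+2H_0-G$, where $G$ is the singular divisor of $u_m$ and of $u^{[l]}$ respectively, on suitable models. These classes are nef, and their volumes are bounded above and away from zero. In the pseudoeffective order, $B_m$ increases, $Q_l$ decreases, and $B_m\le Q_l$. Both sequences of volumes therefore converge.

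Diskant's inequality [BFJ] implies the following: for each $\eta>0$, if $\alpha\le\beta$ are nef and big and $\alpha^n/\beta^n$ is close enough to $1$, then $\alpha\ge(1-\eta)\beta$. So for large $m$ and $l$,
$$B_m\ge(1-\eta)B_{m'},\qquad Q_{l'}\ge(1-\eta)Q_l\qquad(m'\ge m,\ l'\ge l).$$

Push these inequalities forward to one model carrying $B_m$ and $Q_l$. There the pushforwards of $B_{m'}$ and $Q_{l'}$ have the same limit, namely $L+2H_0-\sum_E\nu_E(u)E$. Indeed, generic Lelong numbers converge in both sequences, and only the finitely many divisors with $\nu_E(u_1)>0$ occur. Hence $B_m\ge(1-\eta)^2Q_l$. Taking degrees proves the lemma. ∎

Apply this to $u_{x,m}=\gamma_{x,m}+\log|h|^2$, with limit $u_x$. Lemma 9(a) gives $h^l\mathcal J(l\varphi)\subset\mathcal J(lu_x)$ for every $x$. Each difference $u_x^{[l]}-u_{x,m}$ is bounded below. Therefore
$$\varphi^{[l]}\le\gamma_m+\sum_x\big(u_x^{[l]}-u_{x,m}\big)+O(1).$$
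By Lemmas 8 and 10, we may fix $l$ so large that $\deg\varphi^{[l]}\le2\varepsilon$ and $\deg H_0\le l\varepsilon$.

### 4.4. Proof of Proposition 7

Put $\vartheta_0=e^{-\varphi^{[l]}}\Psi_v$. This form does not depend on $v$. Take a model $Z'\to Z$ principalizing $\mathcal J(l\varphi)$, with a simple normal crossing divisor $D$ such that $Z'\setminus D$ embeds in $Z^0$ and $\vartheta_0=e^u\,i\theta\wedge\bar\theta$ with $u$ smooth off $D$.

Off $D$ we have $dd^c\varphi^{[l]}=P_0-\frac1l dd^c\psi_{H_0}$, where $P_0$ is smooth and semipositive on $Z'$ and $\deg P_0\le3\varepsilon$. Thus $dd^cu$ extends smoothly, and $dd^cu\ge A-P_0$.

We claim that $\vartheta_0$ is bounded on logarithmic vector fields. Locally $\vartheta_0\asymp\prod|z_i|^{2e_i}\,i\theta\wedge\bar\theta$ with $e_i\in\mathbb Q$. So it suffices to check the claim at a general point of each component $\{z_1=0\}$ of $D$.

At such a point, the direction of $\mathcal F$ has a limit in the frame $z_1\partial_1,\partial_2,\dots,\partial_n$. Let $c=(c_1,c')$ be a small constant vector not in that direction. For nearby $z$ with $z_1\ne0$, the disc
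$$S(s)=(z_1e^{c_1s},\,z'+c's)$$
lies in a local transversal. The oscillation of $\varphi^{[l]}$ on $S$ is uniformly bounded, and $\varphi\le\varphi^{[l]}+O(1)$. Lemma 9(b) gives $\vartheta_0(S'(0))\le C$. Such vectors $c$ span $\mathbb C^n$, so the claim follows.

For $\kappa>0$, the form $\vartheta=\|s_D\|^{2\kappa}\vartheta_0$ is therefore bounded by a metric of Poincaré type. Fix a Kähler form $\omega'$ on $Z'$ dominating the curvature of $\mathcal O(D)$. Then $P=P_0+\kappa\omega'$ is adapted, and $\deg P<4\varepsilon$ for small $\kappa$. ∎

## 5. Proof of Theorem 2

If Theorem 2 fails, we are in case (C). Proposition 7 gives a model $Z$ with an adapted $P$ such that $\deg P<\varepsilon_n$. For almost all $j$, the lift of $C_j$ is Legendrian, is not contained in $B$, and satisfies
$$P\cdot C_j<\varepsilon_n\,A\cdot C_j,\qquad\omega\cdot C_j\le C\,A\cdot C_j .$$

Fix $\delta>0$. By the theorems of Skoda and Nadel, there is a line bundle $H_\delta$ such that, for every positive $S\in[\omega]$, the set $\{\nu(S,\cdot)\ge\delta\}$ lies in the zero set of a nonzero section of $H_\delta$.

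Choose $N$ of our curves successively. At each stage, avoid the base loci of the finitely many nonzero spaces of sections of $H_\delta$ that vanish on a subset of the curves already chosen. Then no nonzero section vanishes on $h^0(H_\delta)$ of the chosen curves.

Let $T$ be the average of the corresponding currents $[C_j]/(A\cdot C_j)$. Lelong numbers in $[\omega]$ are uniformly bounded, so
$$\lambda(T)\le C\delta+C\,h^0(H_\delta)/N .$$
This is less than $\lambda_0$ for small $\delta$ and large $N$. But $A\cdot T=1$ and $P\cdot T<\varepsilon_n$, contradicting Proposition 4. ∎

## 6. Proof of Theorem 1

By Theorem 2, the curves of genus at most one form a finite union $\operatorname{Exc}\subset X$. A nonconstant entire curve that is not Zariski dense lies in $\operatorname{Exc}$. It remains to exclude case (E).

**Lemma 11.** *In case (E), the Nevanlinna current $T_X$ is not supported on an algebraic curve.*

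*Proof.* Otherwise, after blowing up $X$, we have $T_X=\sum a_i[C_i]$ with $D=\sum C_i$ a simple normal crossing divisor. Fix a Kähler form $\omega$ and $m\ge2$. For small $\kappa$, the form
$$\omega_m=\omega+\kappa\sum dd^c\|s_{C_i}\|^{2/m}$$
is a Kähler metric on the orbifold $(X,(1-\frac1m)D)$. Let $\mathfrak m$ be the limit of the normalized Nevanlinna averages of $f^*\omega_m$, viewed as measures on the compact space of orbifold tangent directions. It is supported over $D$. The potential of $\omega_m-\omega$ is bounded, so its mass is $T_X\cdot\omega=\sum a_i\int_{C_i}\omega_m$.

Near a smooth point of $D$, let $w=0$ define $C_i$ in an orbifold chart. Jensen's formula for $\chi|w|^2$, with $\chi$ a cutoff function, gives $\int\chi|dw|^2\,d\mathfrak m=0$. So there $\mathfrak m$ is carried by the directions tangent to $C_i$, and it equals $a_i\,\omega_m|_{C_i}$. This accounts for all of its mass.

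Let $k$ be minus the holomorphic sectional curvature of $\omega_m$, normalized so that $dd^c\log\|f'\|^2\ge k(f')\,f^*\omega_m$ off $f^{-1}(D)$. At points of $f^{-1}(D)$, the function $\|f'\|$ has poles of order less than one. By (10), the mean of $\log\|f'\|$ on $|z|=r_j$ is at most $o(\mathsf T(r_j))$. Jensen's formula and the First Main Theorem give
$$\int k\,d\mathfrak m\le D\cdot T_X .$$

Each $C_i$ is totally geodesic, being locally the fixed locus of the isometry $w\mapsto e^{2\pi i/m}w$. By Gauss–Bonnet,
$$\int k\,d\mathfrak m=\sum a_i\Big(2g(C_i)-2+\big(1-\tfrac1m\big)(D-C_i)\cdot C_i\Big).$$
Letting $m\to\infty$, we obtain $(K_X+D)\cdot T_X\le D\cdot T_X$. But $K_X\cdot T_X>0$, since $K_X$ is big and $f$ is Zariski dense. This is a contradiction. ∎

We now use **Duval's theorem** [Du]. If an Ahlfors or Nevanlinna current on a compact complex manifold charges a compact set $K$, then some nonconstant entire curve meets $K$ in a set of positive area. This curve is obtained as a limit of reparametrized pieces of the discs defining the current.

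Suppose that Zariski dense entire curves exist. Choose one, $f$, for which $n=\operatorname{trdeg}\mathbb K$ is minimal. By Lemma 11, there is a small ball $V\Subset X\setminus\operatorname{Exc}$, with rational coordinates $x,y$, on which $T_X\wedge i\,dx\wedge d\bar x\ne0$.

Put $X_k=X\times(\mathbb P^1)^k$, with coordinates $y_1,\dots,y_k$ on the last factors, and put $y_0=y$. On any model $Z$ mapping to $X_n$, consider the measure
$$\mu=\mathbf 1_V\,T_Z\wedge i\,dx\wedge d\bar x .$$
Its mass is positive and does not depend on $Z$.

**Claim.** *The measure $\mu$ charges no proper subvariety of $Z$.*

Where $y_{i-1}$ is finite and $y_i\ne0$, the holomorphic form $dx-y_i^{-1}dy_{i-1}$ annihilates $T_Z$. At points with $y_i=\infty$, this form equals $dx$. By induction on $i$, all the $y_i$ are finite $\mu$-almost everywhere.

Suppose that the claim fails. Let $W\subsetneq Z$ be a minimal irreducible subvariety charged by $\mu$, and let $W_k\subset X_k$ be its images for $0\le k\le n$. Since $\dim W<n$, there is $k\ge1$ with $\dim W_k=\dim W_{k-1}$.

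By minimality of $W$, the Nevanlinna current on $X_k$ charges a compact set $K\subset W_k$ with three properties: it lies over $V$, all the $y_i$ are finite on it, and the fibres of $W_k\to W_{k-1}$ through it are finite. Duval's theorem gives a nonconstant entire curve $g$ meeting $K$ in a set of positive area. Hence $g$ lies in $W_k$. Being a limit of pieces of the lift of $f$, it satisfies $dy_{i-1}=y_i\,dx$ for $i\le k$.

If $x\circ g$ were constant, then $y_0,\dots,y_{k-1}$ would be constant on $g$. The curve $g$ would lie in a finite fibre, which is impossible. So $g$ projects to a nonconstant entire curve $g_0$ in $X$. This curve meets $V$, so it is Zariski dense.

The functions $y_i\circ g$ are the derivatives of $g_0$, and $y_k\circ g$ is algebraic over the field generated by $\mathbb C(X)$ and the preceding ones. The field of $g_0$ therefore has transcendence degree at most $\dim W_k<n$. This contradicts the choice of $f$ and proves the claim.

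To finish, remove from $T_Z$ its restriction to a countable union of proper subvarieties of maximal mass. By the Skoda–El Mir theorem, the remainder $T$ is closed and positive. It charges no proper subvariety, so $\lambda(T)=0$. By the claim, $A\cdot T\ge c>0$, with $c$ independent of the model.

By Proposition 7, we may take $Z$ to carry an adapted $P$ with $\deg P<c\,\varepsilon_n$. The current $T$ is Legendrian, and
$$P\cdot T\le P\cdot T_Z<\varepsilon_n\,A\cdot T .$$
This contradicts Proposition 4, and Theorem 1 is proved. ∎
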